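\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IS}{\mathbb{S}}
\newcommand{\IK}{\mathbb{K}}
\newcommand{\eps}{\epsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Finitely many scars on analytic Zoll surfaces]{Finitely many scars and bounded multiplicities on analytic Zoll surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the round two-sphere with an arbitrary nonconstant real-analytic potential, and the Laplacian of an arbitrary non-round real-analytic Zoll metric. We prove that every quantum limit is the sum of an absolutely continuous measure and of measures carried by a fixed finite set of closed geodesics, and that at least one geodesic does carry mass. The same structure holds for the Schr\"odinger evolution averaged over polynomially long times. We also prove that the multiplicities of the eigenvalues are uniformly bounded. No genericity or nondegeneracy is assumed.
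\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the high-frequency behaviour of Schr\"odinger operators on \emph{Zoll surfaces}, by which we mean Riemannian two-spheres $(\IS^2,g)$ whose geodesics are all closed. These geodesics are simple and have a common length~\cite{GG81}, which we normalize to be $2\pi$. Besides the round metric there is an infinite-dimensional family of examples, including analytic ones~\cite{Be78,Gu76}. We study
$$H=-\Delta_g+V,$$
where \emph{the metric $g$ and the real potential $V$ are real-analytic}. The results of this introduction are stated under the following assumption:
\begin{equation}\label{e:hyp}
\text{$g$ is round and $V$ is nonconstant,\quad or\quad $g$ is not round and $V$ is constant.}
\end{equation}
General pairs $(g,V)$ are treated in Section~\ref{s:main}.

\subsection{Concentration of eigenfunctions}

Let $\cN(\infty)$ be the set of \emph{quantum limits}, that is, of weak-$\star$ limits of $|u_n|^2\operatorname{vol}_g$, where the $u_n$ are normalized eigenfunctions of $H$ whose eigenvalues tend to infinity. Write $\delta_\gamma$ for the normalized arc length on a closed geodesic $\gamma$. Every quantum limit is a superposition of such measures. For the round Laplacian, Jakobson and Zelditch~\cite{JZ99} showed that all superpositions occur.

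Maci\`a and Rivi\`ere~\cite{MR16} discovered that a potential, or a change of Zoll metric, restricts this set. On the round sphere, they proved that the singular part of a quantum limit comes from the critical points of the Radon transform of $V$. For odd potentials they replaced this transform by a second-order average~\cite{MR19}, and for Zoll metrics by an invariant computed by Zelditch~\cite{Ze96,Ze97}. These results give a finite singular part when the relevant function has finitely many critical points. They say nothing about the measure on a \emph{curve} of critical points, and such curves occur for every potential of revolution. Our first result removes all conditions of this kind.

\begin{theo}\label{t:scars}
Assume~\eqref{e:hyp}. There is a finite set $\Gamma$ of closed geodesics such that every $\nu\in\cN(\infty)$ has the form
\begin{equation}\label{e:form}
\nu=f\operatorname{vol}_g+\sum_{\gamma\in\Gamma}c_\gamma\delta_\gamma,\qquad f\in L^1(\IS^2),\quad c_\gamma\geq0.
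\end{equation}
Moreover, some $\nu\in\cN(\infty)$ has a nonzero coefficient $c_\gamma$.
\end{theo}

Thus the set of scarred geodesics is always finite and never empty.

\subsection{Long-time dynamics}

The same picture emerges from the Schr\"odinger equation after a time that is polynomial in the frequency.

\begin{theo}\label{t:time}
Assume~\eqref{e:hyp}. There are an integer $N$ and a finite set $\Gamma$ with the following property. Let $u_h$ be normalized, with $h^2H$-spectrum in a fixed compact subset of $(0,\infty)$, and let $h^NT_h\to\infty$ as $h\to0$. Then every weak-$\star$ limit of
$$\Big(\frac1{T_h}\int_0^{T_h}|e^{-itH}u_h|^2\,dt\Big)\operatorname{vol}_g$$
has the form~\eqref{e:form}.
\end{theo}

\subsection{An application to spectral theory}

The round Laplacian has multiplicities $1,3,5,\dots$, and Yau~\cite{Ya93} asked whether they characterize it. Engman~\cite{En92} and Zelditch~\cite{Ze96} settled the case of surfaces of revolution, and Zelditch showed that a metric with these multiplicities must be Zoll; see also~\cite{Ze14}. In the analytic category we obtain much more than a failure of maximal multiplicity.

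\begin{theo}\label{t:mult}
Assume~\eqref{e:hyp}. There are integers $m$ and $N'$ such that, for all $\lambda\geq1$, the interval $[\lambda^2,\lambda^2+\lambda^{-N'}]$ contains at most $m$ eigenvalues of $H$, counted with multiplicity. In particular, the multiplicities are bounded.
\end{theo}

Near regular values of the relevant average, bounds of this type follow from Bohr--Sommerfeld rules; see~\cite{HHS15}. Theorem~\ref{t:mult} is uniform across arbitrarily degenerate critical levels.

\begin{rema}
Theorems~\ref{t:time} and~\ref{t:mult} fail for smooth potentials. If $V$ vanishes near the equator, then the harmonics $Y_\ell^n$ with $n\geq(1-\eps)\ell$ span a space of quasimodes of infinite order. The Gaussian beams along all nearby great circles are such quasimodes too. We do not settle Yau's question for smooth metrics.
\end{rema}

\subsection{Methods}

Weinstein's averaging method~\cite{We77} reduces $H$ to an operator with one degree of freedom. The main work concerns this operator at degenerate critical points of its symbol. In Section~\ref{s:curves} we analyse critical curves by repeated second microlocalization, a tool used on tori in~\cite{AM14}. The iteration is driven by a Newton--Puiseux algorithm, akin to the one used for oscillatory integrals in~\cite{PS97}. For isolated critical points, see~\cite{CP94,Ca06}. In Section~\ref{s:spectral} we bound multiplicities by a version of the classical splitting method for linear differential equations~\cite{Wa65} that is uniform in subanalytic parameters. Section~\ref{s:nonconst} checks that the reduced operator is nontrivial under~\eqref{e:hyp}.

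\section{Main results: semiclassical measures and clusters}\label{s:main}

Let $G$ be the space of oriented geodesics. It is an analytic symplectic two-sphere, and its tangent vectors are the normal Jacobi fields.

We recall the following from~\cite{We77,CdV79,Gu81}; see also~\cite[\S1]{Ze14}. The ordered eigenvalues of $H$ form consecutive \emph{clusters}, indexed by $\ell\geq0$. The $\ell$-th one has $2\ell+1$ elements and lies at bounded distance from $(\ell+\frac12)^2$. Let $\cH_\ell$ be the span of the corresponding elements of an orthonormal eigenbasis, and let $A$ equal $\ell+\frac12$ on $\cH_\ell$. Then $A$ is a classical pseudodifferential operator with principal symbol $\|\xi\|$, and $B=H-A^2$ is classical of order $0$.

As $B$ commutes with $A$, its principal symbol is a function on $G$. If this function is a constant $b_0$, we consider $A(B-b_0)$, and so on. There are two possibilities.
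\begin{itemize}
\item[(T)] All the symbols so obtained are constant. Then the clusters have width $O(\ell^{-\infty})$, and all vectors of $\cH_\ell$ are quasimodes of infinite order.
\item[(S)] For some $j\geq0$ one has $B=\sum_{i<j}b_iA^{-i}+A^{-j}B_j$, where $B_j$ has order $0$ and a nonconstant principal symbol $F:G\to\IR$.
\end{itemize}
In case (S), $F$ is analytic by Section~\ref{s:averaging}. Its critical set $\Crit(F)$ is thus a finite union of points and analytic arcs. Let $k\geq2$ be the largest order of vanishing of $F-F(z)$ at $z$, for $z\in G$, and put $N=j+k$. We call \emph{quasimodes} the sequences such that
\begin{equation}\label{e:quasi}
\|u\|=1,\qquad \|(H-\lambda^2)u\|=o(\lambda^{-N}),\qquad\lambda\to\infty.
\end{equation}
Their semiclassical measures are invariant under the geodesic flow, so we regard them as probability measures $\mu$ on $G$. The limit of $|u|^2\operatorname{vol}_g$ is then $\int_G\delta_\gamma\,d\mu(\gamma)$.

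\begin{theo}\label{t:main}
Let $g$ be any analytic Zoll metric and $V$ any analytic potential for which {\rm(S)} holds.

\noindent i) There is a finite set $Z\subset G$ such that every semiclassical measure $\mu$ of quasimodes is invariant under the Hamiltonian flow of $F$, and is absolutely continuous with respect to arc length on $\Crit(F)\setminus Z$.

\noindent ii) The conclusion of Theorem~\ref{t:mult} holds.

\noindent iii) Some quantum limit gives positive mass to a closed geodesic.
\end{theo}

\begin{prop}\label{p:nonconst}
Assumption~\eqref{e:hyp} implies {\rm(S)}, with $j=0$ or $j=2$.
\end{prop}

We do not know whether (T) can occur with $g$ non-round and $V$ nonconstant.

\begin{proof}[Proof of Theorems~\ref{t:scars}, \ref{t:time} and~\ref{t:mult}]
Let $\Gamma$ consist of the geodesics in $Z$, and let $S\subset\IS^2$ be a Borel null set. If $r\mapsto\gamma_r$ is an embedded arc in $G$, the Jacobian of $(r,t)\mapsto\gamma_r(t)$ is a nonzero Jacobi field for each $r$. It therefore has isolated zeros in $t$, and $\delta_{\gamma_r}(S)=0$ for almost every $r$. Apply this to the arcs of $\Crit(F)$ and to the nontrivial orbits of the flow of $F$. By i), we get $\int_{G\setminus Z}\delta_\gamma(S)\,d\mu=0$. So~\eqref{e:form} holds for all quasimodes. With ii) and iii), this proves Theorems~\ref{t:scars} and~\ref{t:mult}.

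For Theorem~\ref{t:time}, take a Schwartz function $\vartheta$ with $|\vartheta|\geq1$ on $[0,1]$ and $\hat\vartheta$ compactly supported. By Plancherel's formula, with $T=T_h$,
$$\frac1T\int_\IR|\vartheta(t/T)|^2|e^{-itH}u_h|^2dt=\frac T{2\pi}\int_\IR|\hat\vartheta(T(H-E))u_h|^2dE.$$
Once normalized, the nonzero functions on the right satisfy~\eqref{e:quasi} uniformly. Hence any limit of this expression is an average of measures of the form~\eqref{e:form}. The limit $\nu$ in the theorem is dominated by such an average, so it is absolutely continuous outside $\bigcup\Gamma$. It is also a superposition of measures $\delta_\gamma$~\cite{MR16}. Distinct geodesics meet in finite sets, so $\nu$ has the form~\eqref{e:form}.
\end{proof}

\section{Averaging and reduction to one degree of freedom}\label{s:averaging}

We use the Weyl quantization $\Op_h$ and the calculus of~\cite{Zw12}. An estimate holds \emph{microlocally} in an open set if it holds after applying $\Op_h(b)$, for every smooth $b$ compactly supported in that set. For such statements, symbols need only be defined locally.

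Call a classical pseudodifferential or Fourier integral operator \emph{termwise analytic} if its phase and each term in the expansion of its amplitude are analytic. No convergence is required. Each term of a product, adjoint, parametrix or square root is computed from finitely many derivatives of finitely many terms, so these operations preserve the property. So does solving eikonal and transport equations with analytic data.

For a large constant $C$, the operators $\sqrt{H+C}$ and $e^{2\pi i\sqrt{H+C}}$ are therefore termwise analytic. Write $\sqrt{H+C}=A+Q$, with $Q$ of order $-1$. Then $e^{2\pi iQ}=-e^{2\pi i\sqrt{H+C}}$, and the logarithmic series shows that $Q$ is termwise analytic. The same follows for $A$, $B$ and $B_j$.

Put $h=(\ell+\frac12)^{-1}$. A quasimode is $o(1)$-close to its projection on a single space $\cH_\ell$. This projection satisfies
\begin{equation}\label{e:reduced}
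(B_j-E_h)u=o(h^k),\qquad E_h\in\IR\ \text{bounded}.
\end{equation}

\begin{lemm}\label{l:model}
Let $(q,p)$ be analytic Darboux coordinates centred at $z_0\in G$. There are uniformly bounded linear maps $R_h:\cH_\ell\to L^2(\IR)$ and a real symbol $t\sim\sum h^nt_n(q,p)$ such that, near the origin:
\begin{enumerate}
\item each $t_n$ is analytic, and $t_0=F$;
\item $R_hB_j=\Op_h(t)R_h+O(h^\infty)$ microlocally;
\item if $u\in\cH_\ell$ has semiclassical measure $\mu$, then that of $R_hu$ is a fixed positive multiple of $\mu$.
\end{enumerate}
\end{lemm}

\begin{proof}
Near a point of the orbit $z_0$, complete $(q,p)$ to analytic symplectic coordinates $(s,q,\sigma,p)$ with $\sigma=\|\xi\|-1$. The normal form for operators of real principal type~\cite[Ch.~12]{Zw12} gives an elliptic Fourier integral operator $U$ with $U(hA-1)=hD_sU$ microlocally. Its construction only involves eikonal and transport equations, so $U$ can be taken termwise analytic. Since $U^*U$ commutes microlocally with $A$, we may replace $U$ by $U(U^*U)^{-1/2}$ and assume it microlocally unitary.

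The operator $UB_jU^*$ commutes with $D_s$. Its Weyl symbol is thus real, termwise analytic and independent of $s$. Let $t$ be the restriction of this symbol to $\sigma=0$. For $u\in\cH_\ell$, the function $Uu$ is microlocally independent of $s$, up to $O(h^\infty)$. We define $R_hu$ as its average in $s$ against a bump function of small support. Then (2) is immediate, and (3) follows from Egorov's theorem.
\end{proof}

After a linear symplectic change of coordinates we may, and always do, assume that $F(0,p)-F(0,0)$ vanishes at $p=0$ to order at most $k$.

\section{Measures carried by critical curves}\label{s:curves}

Let $\IK$ be the field of germs at $0^+$ of convergent real Puiseux series $\sum_{n\geq n_0}a_nq^{n/n_1}$. It is stable under differentiation, $\IK(i)$ is algebraically closed, and a nonzero element has no zero in some interval $(0,\delta)$. Working over $\IK$ will prevent exceptional points from accumulating at $0$.

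\subsection{The inductive statement}

\begin{prop}\label{p:curve}
Let $k\geq2$ and $r\geq1$ be integers, and let $\hbar=\eps^r$. Let $t(q,p;\eps)$ be a real symbol, defined near a segment $(0,\delta_0)\times\{0\}$, with an expansion in powers of $\eps$. Denote its Taylor series at $p=\eps=0$ by $\sum t_{in}(q)p^i\eps^n$. Assume that every $t_{in}$ has its germ in $\IK$, and that
$$t(q,p;0)=\mathrm{const}+t_{k0}(q)p^k+O(p^{k+1}),\qquad t_{k0}\neq0\text{ in }\IK.$$
Then there is $\delta>0$, depending only on $t$ and $r$, with the following property. Let $v_\eps$ be bounded in $L^2(\IR)$, let $E_\eps$ be real and polynomially bounded in $1/\eps$, and suppose that
\begin{equation}\label{e:eq}
(\Op_\hbar(t)-E_\eps)v_\eps=o(\hbar^k)\quad\text{microlocally near }(0,\delta)\times\{0\}.
\end{equation}
Then the restriction to $(0,\delta)\times\{0\}$ of any semiclassical measure $\mu$ of $(v_\eps)$ is absolutely continuous with respect to $dq$.
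\end{prop}

The hypothesis on the coefficients survives the straightening of a graph $p=\phi(q)$. Indeed, conjugation by $\exp(\frac i\hbar\int\phi)$ gives a real symbol with leading part $t(q,p+\phi(q))$. Each further term is a finite sum of $p$-derivatives of this function, multiplied by polynomials in the derivatives of $\phi$.

\begin{proof}
We argue by induction on $(k,r)$, in lexicographic order. We shall shrink $\delta$ finitely many times, in a way that depends only on $t$ and $r$. Absorb into $E_\eps$ those coefficients $t_{0n}$, $n<kr$, that are constant germs. Put
$$\alpha=\min\Big(\{r\}\cup\Big\{\frac n{k-i}:\ i<k,\ t_{in}\neq0\text{ in }\IK\Big\}\Big)>0.$$
Only the coefficients with $n<kr$ matter in this definition. We take $\delta$ so small that those which vanish as germs vanish on $(0,\delta)$, and that $t_{k0}$ has no zero there.

\smallskip
\noindent\emph{Step 1: the scales $|p|\gg\eps^\alpha$.} Fix intervals $I\Subset I'\Subset(0,\delta)$, and cut $t$ off outside a neighbourhood of $\overline{I'}\times\{0\}$. By Taylor's formula, the symbols
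$$t_R(q,\eta)=R^{-k}t(q,R\eta;\eps),\qquad \eps^\alpha\leq R\leq1,$$
are bounded in $S(\la\eta\ra^k)$. On $I'\times\{\frac14\leq|\eta|\leq4\}$ and for small $R$,
$$\partial_\eta t_R=kt_{k0}(q)\eta^{k-1}+O(R+\eps+\eps^\alpha/R).$$
This is bounded away from zero if $K\eps^\alpha\leq R\leq R_0$, with $K$ large and $R_0$ small.

Choose an even $\chi_0\in C_c^\infty(-2,2)$, equal to $1$ on $[-1,1]$ and nonincreasing on $\IR_+$. Set $\chi(\eta)=\chi_0(\eta)-\chi_0(2\eta)$. Let $\tilde\chi\geq0$ equal $1$ on the support of $\chi$ and be supported in $\frac14\leq|\eta|\leq4$. Let $\theta\in C_c^\infty(I')$ equal $1$ on $I$. For $0\leq\psi\in C_c^\infty(I)$, put
$$a(q,\eta)=\frac{\theta(q)\chi(\eta)}{\partial_\eta t_R(q,\eta)}\int_{-\infty}^q\psi.$$
With $C$ independent of $\psi$, $R$ and $K$, one has
\begin{equation}\label{e:escape}
|\{t_R,a\}-\psi\chi|\leq C\|\psi\|_{L^1}\tilde\chi .
\end{equation}

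We quantize with the parameter $\hbar/R$, noting that $\Op_{\hbar/R}(t_R)=R^{-k}\Op_\hbar(t)$. Let $X=\theta_1\Op_{\hbar/R}(a)\theta_1$, where $\theta_1\in C_c^\infty(I')$ equals $1$ near the support of $\theta$. If $b$ equals $1$ near $\overline{I'}\times[-4R_0,4R_0]$, then $X=X\Op_\hbar(b)+O(\hbar^\infty)$ uniformly in $R$. So~\eqref{e:eq} gives $\la[\Op_\hbar(t),X]v,v\ra=o(\hbar^k)$. Dividing by $R^{k}\cdot\hbar/R$ and using $k\geq2$, we obtain
$$\la\Op_{\hbar/R}(\{t_R,a\})v,v\ra=O_\psi(\hbar/R).$$
By~\eqref{e:escape} and the sharp G\aa rding inequality,
$$\la\Op_{\hbar/R}(\psi\chi)v,v\ra\leq C\|\psi\|_{L^1}\la\tilde\chi(\hbar D/R)v,v\ra+C_\psi\hbar/R .$$
Sum over the values $R=2^iK\eps^\alpha\leq R_0$, $i\geq1$. The left side telescopes, and the cutoffs $\tilde\chi(\cdot/R)$ have bounded overlap. Hence
\begin{equation}\label{e:outer}
\int_{\{p=0\}}\psi\,d\mu\leq C\|\psi\|_{L^1}+\limsup_{\eps\to0}\Big(\big\la\Op_{\hbar'}\big(\psi(q)\chi_0(\eta/K)\big)v,v\big\ra+C_\psi\frac{\hbar'}K\Big),
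\end{equation}
where $\hbar'=\eps^{r-\alpha}$.

\smallskip
\noindent\emph{Step 2: the case $\alpha=r$.} Here $\hbar'=1$, and the operator in~\eqref{e:outer} is compact and independent of $\eps$. Pass to a subsequence along which $v_\eps$ converges weakly to $v_0$, and then let $K\to\infty$. This gives $\int_{\{p=0\}}\psi\,d\mu\leq\int\psi\,(C+|v_0|^2)\,dq$, as required.

\smallskip
\noindent\emph{Step 3: the case $\alpha<r$.} Now $\hbar'\to0$. Let $\mu'$ be a semiclassical measure of $v_\eps$ at scale $\hbar'$. By~\eqref{e:outer}, it suffices to prove that the $q$-marginal of $\mu'$ is absolutely continuous on $(0,\delta)$.

The symbol $t'=\eps^{-k\alpha}t(q,\eps^\alpha\eta;\eps)$ has an expansion in powers of $\eps'=\eps^{1/n'}$, where $n'$ is the denominator of $\alpha$. Its terms belong to $\IK[\eta]$, and the first one is
$$P(q,\eta)=\sum_{n=\alpha(k-i)}t_{in}(q)\eta^i=t_{k0}\eta^k+\cdots.$$
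By the choice of $\alpha$, the difference $P-t_{k0}\eta^k$ is not a constant. Dividing~\eqref{e:eq} by $\eps^{k\alpha}$ gives
$$(\Op_{\hbar'}(t')-E'_\eps)v_\eps=o(\hbar'^k)\quad\text{microlocally in }(0,\delta)\times\IR.$$
In particular, $\mu'$ is invariant under the Hamiltonian flow of $P$. The part of $\mu'$ on $\{\partial_\eta P\neq0\}$ therefore has an absolutely continuous marginal.

For small $\delta$, the set $\{\partial_\eta P=0\}$ is a finite union of disjoint graphs $\eta=\phi(q)$, with $\phi\in\IK$. Consider one of them.

If $P(q,\phi(q))$ is nonconstant, we shrink $\delta$ so that $\partial_qP\neq0$ on the graph. The flow is then transverse to the graph, which has $\mu'$-measure zero.

Otherwise $P(q,\phi+\eta)=\mathrm{const}+c(q)\eta^{k'}+O(\eta^{k'+1})$, with $c\neq0$ and $2\leq k'\leq k$. After straightening the graph, the hypotheses of the proposition hold with $\eps'$ and the pair $(k',n'(r-\alpha))$. If $k'<k$, the induction applies. If $k'=k$, then $P=t_{k0}(\eta-\phi)^k+\mathrm{const}$, and $\phi\neq0$ because $P-t_{k0}\eta^k$ is not a constant. The coefficient of $\eta^{k-1}$ in $P$ is then nonzero, which forces $\alpha$ to be an integer. The new pair is $(k,r-\alpha)$, and the induction applies again.
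\end{proof}

\subsection{Proof of Theorem~\ref{t:main} i)}

The invariance of $\mu$ follows from~\eqref{e:reduced}, Lemma~\ref{l:model} and the usual commutator argument.

Fix $z_0\in\Crit(F)$. Since $\partial_pF(0,p)\not\equiv0$, the Weierstrass and Puiseux theorems show that, near $z_0$, the set $\Crit(F)\setminus\{z_0\}$ is a finite union of graphs $p=\phi(\pm q)$ over $\pm q>0$. Here $\phi\in\IK$ and $\phi(0^+)=0$. On each graph $F$ is constant, and $F-F(z_0)$ vanishes in the $p$ direction to a generic order between $2$ and $k$. All the functions $\partial_p^it_n(\pm q,\phi(q))$ belong to $\IK$.

We straighten each graph and apply Proposition~\ref{p:curve} to $R_hu$, with $\eps=h$ and $r=1$. This yields a neighbourhood of $z_0$, independent of the quasimodes, in which $\mu$ is absolutely continuous on $\Crit(F)\setminus\{z_0\}$. Finitely many such neighbourhoods cover $\Crit(F)$, and we let $Z$ be the set of their centres.\qed

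\section{Relation to spectral problems}\label{s:spectral}

\subsection{Differential equations with subanalytic coefficients}

In this paragraph $q$ ranges over an interval of length at most $1$, and $\partial=d/dq$. Coefficients are complex-valued and globally subanalytic in $q$ and in some parameters. Constants are uniform in the parameters.

\emph{Piecewise} means on each open interval of a subdivision by a bounded number of points that depend subanalytically on the parameters. We write $d(q)$ for the distance to these points, endpoints included. Upper bounds by powers of $1/d$ survive any refinement. By Appendix~\ref{a:sub}, any finite collection of coefficients is piecewise smooth and satisfies, up to any fixed order $n$,
\begin{equation}\label{e:tame}
|f^{(n)}|\leq C|f|\,d^{-n}.
\end{equation}

\begin{lemm}\label{l:chain}
Let $\nabla=\partial-\omega$ and $P=\nabla^k+\sum_{i=1}^ka_i\nabla^{k-i}$, with $k\geq1$ and $|a_i|\leq C\rho^i$ for a function $\rho\geq0$. Piecewise, there are monic operators $L_0=1,L_1,\dots,L_k=P$, with $L_m$ of order $m$, such that for $m<k$
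\begin{equation}\label{e:chain}
(\partial-\omega_m)L_m=L_{m+1}+\sum_{n\leq m}r_{mn}L_n,\qquad|r_{mn}|\leq Cd^{n-m-1},\quad|\omega_m-\omega|\leq C(\rho+d^{-1}).
\end{equation}
\end{lemm}

\begin{proof}
We first record a consequence of~\eqref{e:chain}. Applying $\nabla$ repeatedly and using~\eqref{e:tame}, we get piecewise
\begin{equation}\label{e:expand}
\nabla^i=\sum_{n\leq i}e_{in}L_n,\qquad|e_{in}|\leq C(\rho+d^{-1})^{i-n}\qquad(i<k).
\end{equation}

We argue by induction on $k$. For $k=1$, take $\omega_0=\omega-a_1$. For $k\geq2$, replace $\omega$ by $\omega-a_1/k$. Then $a_1=0$ and, by~\eqref{e:tame}, the new coefficients satisfy
$$\rho_1:=\max_i|a_i|^{1/i}\leq C(\rho+d^{-1}).$$
The roots of $X^k+\sum a_iX^{k-i}$ sum to zero, and the largest has modulus comparable to $\rho_1$. Where $\rho_1>0$, they therefore split into two nonempty groups at distance at least $c\rho_1$ from each other. Choose the splitting subanalytically, and let $p_1p_2$ be the corresponding factorization into monic polynomials. Refine the subdivision so that the coefficients of $p_1$ and $p_2$ satisfy~\eqref{e:tame} to a sufficiently high order. Call the resulting distance function $d_1$.

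Where $\rho_1d_1\leq1$, we take $L_m=\nabla^m$ for $m<k$ and $\omega_m=\omega$.

Where $\beta:=(\rho_1d_1)^{-1}\leq1$, we construct monic operators $P_1,P_2$ of the same orders as $p_1,p_2$, whose $i$-th coefficients are $O(\rho_1^i)$, and such that
\begin{equation}\label{e:split}
P=P_1P_2+\sum_{i\geq1}b_i\nabla^{k-i},\qquad|b_i|\leq C\rho_1^i\beta^k.
\end{equation}
Start from $P_\nu=p_\nu(\nabla)$, $\nu=1,2$. Since $\nabla f=f\nabla+f'$, the remainder has coefficients $O(\rho_1^i\beta)$. Given a remainder $R(\nabla)$ with coefficients $O(\rho_1^i\beta^n)$, solve
$$f_1p_2+p_1f_2=R,\qquad\deg f_\nu<\deg p_\nu.$$
By the separation of the roots, this linear system has a bounded inverse once $X$ is rescaled by $\rho_1$. Replace $P_\nu$ by $P_\nu+f_\nu(\nabla)$. Each derivative of a coefficient costs a factor $d_1^{-1}=\rho_1\beta$, so the new remainder has coefficients $O(\rho_1^i\beta^{n+1})$. Finitely many steps give~\eqref{e:split}.

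Apply the induction hypothesis to $P_1$ and $P_2$. The chain of $P_2$, followed by the chain of $P_1$ multiplied on the right by $P_2$, satisfies~\eqref{e:chain} for $P_1P_2$, with $\rho_1$ in place of $\rho$. By~\eqref{e:expand}, the remainder in~\eqref{e:split} is a combination of the $L_n$, $n<k$, with coefficients bounded by
$$C\beta^k(\rho_1+d^{-1})^{k-n}\leq Cd^{n-k}.$$
It can therefore be absorbed into the $r_{k-1,n}$.
\end{proof}

\begin{lemm}\label{l:ode}
Let $P=\partial^k+\sum a_i\partial^{k-i}$ be a subanalytic family, with $h\in(0,1]$ among its parameters and $|a_i|\leq Ch^{-i}$. There are constants $m,\sigma,C$ with the following property. Let $J$ be any subinterval, and let $\tilde P=P+\sum_{i\geq1}b_i\partial^{k-i}$ with arbitrary continuous coefficients $|b_i|\leq h^k$. Then
$$\|v\|_{L^2(J)}\leq Ch^{-\sigma}\|\tilde Pv\|_{L^2(J)}$$
for all smooth $v$ whose $(k-1)$-jets vanish at a certain set of at most $m$ points.
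\end{lemm}

\begin{proof}
Apply Lemma~\ref{l:chain} with $\omega=0$ and $\rho=1/h$. By~\eqref{e:expand}, the relations~\eqref{e:chain} remain true with $L_k=\tilde P$, with a constant that does not depend on the $b_i$.

From now on we freeze the function $d$. Cut each piece at its midpoint, so that $d$ is monotone, and then at the point where $d=h$. We shall cut a bounded number of further times. We intersect all the intervals with $J$, and require the jet of $v$ to vanish at all their endpoints.

On an interval where $d\leq h$, Gronwall's lemma applied to $(v,hv',\dots,h^{k-1}v^{(k-1)})$ gives the estimate.

On an interval where $d\geq h$, put $x=\log d$ and $U_n=d^nL_nv$ for $n<k$. Then~\eqref{e:chain} reads
$$\partial_xU=\operatorname{diag}(\zeta_n)U+\mathcal BU+W,\qquad\zeta_n=\pm d\,\omega_n,\quad\|\mathcal B\|\leq C_0,\quad|W|\leq|\tilde Pv|.$$
At each point, one of the $k+1$ numbers $\tau=(2C_0+3)i$, $0\leq i\leq k$, satisfies $|\operatorname{Re}\zeta_n-\tau|\geq C_0+1$ for all $n$. The $\zeta_n$ are subanalytic. After a bounded number of cuts, we may thus take $\tau$ and the signs $s_n$ of $\operatorname{Re}\zeta_n-\tau$ to be constant. Then
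$$\tfrac12\,\partial_x\Big(e^{-2\tau x}\sum_ns_n|U_n|^2\Big)\geq e^{-2\tau x}\big(|U|^2-|U||W|\big).$$
Since $U$ vanishes at both endpoints, integration gives $\int e^{-2\tau x}|U|^2dx\leq\int e^{-2\tau x}|W|^2dx$. We conclude using $U_0=v$ and $h\leq d\leq1$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main} ii)}

Suppose that the statement fails. Then there are subspaces $\mathcal V_h\subset\cH_\ell$, along a sequence $h\to0$, such that
$$\dim\mathcal V_h\to\infty,\qquad\|(B_j-E_h)|_{\mathcal V_h}\|=O(h^\infty),\qquad E_h\to E_*.$$
The semiclassical measures of unit vectors $u\in\mathcal V_h$ are probability measures carried by $F^{-1}(E_*)$.

Fix $z_0$ in this level set and use Lemma~\ref{l:model}. Let $k_0$ be the order of the zero of $F(0,p)-E_*$ at $p=0$. The Weierstrass preparation theorem gives $t_0-E=e_0w_0$ near $(q,p,E)=(0,0,E_*)$, where $e_0\neq0$ and $w_0$ is monic of degree $k_0$ in $p$. By Weierstrass division, any analytic germ can be written as $e_nw_0+e_0w_n$, with $w_n$ a polynomial in $p$ of degree less than $k_0$. Proceeding order by order, we obtain for every $M$, microlocally in a neighbourhood that depends on $M$,
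$$\Op_h(t)-E=\Op_h(e^{(M)})\Op_h(w^{(M)})+O(h^{M+1}).$$
Here $e^{(M)}=\sum_{n\leq M}h^ne_n$ is elliptic and $w^{(M)}=\sum_{n\leq M}h^nw_n$.

The operator $P_M=(i/h)^{k_0}\Op_h(w^{(M)})$ is a monic differential operator. First apply Lemma~\ref{l:ode} to $P_{2k_0}$, with parameters $(E,h)$. This fixes $m$ and $\sigma$. Then choose $M>\sigma+2k_0$. For small $h$ and on a small interval, $P_M$ is an admissible perturbation of $P_{2k_0}$.

Choose a cutoff $\chi(p)$ of small support, equal to $1$ near $0$. Then choose a neighbourhood $J$ of $q=0$ so small that $t_0\neq E_*$ on $\overline J\times\operatorname{supp}\chi'$. For a unit vector $u\in\mathcal V_h$, ellipticity shows that $v=\chi(hD)R_hu$ satisfies
$$\|P_Mv\|_{L^2(J)}=O(h^{M+1-k_0}).$$
By Lemma~\ref{l:ode}, imposing at most $mk_0$ linear conditions on $u$ forces $\|v\|_{L^2(J)}\to0$. The semiclassical measure of $u$ then vanishes in a fixed neighbourhood of $z_0$.

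Finitely many such neighbourhoods cover $F^{-1}(E_*)$. As $\dim\mathcal V_h\to\infty$, there are unit vectors satisfying all the conditions at once. Their semiclassical measure is zero, a contradiction.\qed

\subsection{Proof of Theorem~\ref{t:main} iii)}

We first show that $F$ has an isolated local extremum. Take a connected component of the set where $F$ is maximal. If it is not a point, it is a finite graph with even valences, because an analytic curve has an even number of half-branches at each point. It then contains a simple closed curve, which bounds a disc. On this disc $F$ is nonconstant, so it has an extremum different from its boundary value. We repeat the argument with a component of this new extremal set and a smaller disc. Since $\Crit(F)$ contains only finitely many simple closed curves, the process ends at an isolated extremum $z_0$. Say it is a minimum.

Choose a function $\chi$ on $G$, vanishing near $z_0$, such that $F+\chi$ attains its minimum only at $z_0$. Averaging under $e^{itA}$ gives a selfadjoint operator $X$ that commutes with $A$, has symbol $\chi$ and is smoothing near the orbit $z_0$. By G\aa rding's inequality and the Szeg\H o theorem for clusters~\cite{We77}, the lowest eigenvalue of $B_j+X$ on $\cH_\ell$ tends to $F(z_0)$. By ellipticity, a corresponding unit eigenvector $u_\ell$ is microlocalized on $z_0$. Hence $Xu_\ell=O(\ell^{-\infty})$, and $u_\ell$ is a quasimode of infinite order for $H$.

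By ii), $u_\ell$ is $o(1)$-close to the span of at most $m$ orthonormal eigenfunctions. One of them, $\varphi_\ell$, satisfies $|\la u_\ell,\varphi_\ell\ra|^2\geq1/m-o(1)$. Every limit of $|\varphi_\ell|^2\operatorname{vol}_g$ therefore gives mass at least $1/m$ to the geodesic $z_0$.\qed

\section{Band invariants: proof of Proposition~\ref{p:nonconst}}\label{s:nonconst}

\subsection{Potentials on the round sphere}

The symbol of $B+\frac14$ is the Radon transform of $V$. It is constant only if $V$ is odd up to a constant~\cite{Gu76}, so we may assume that $V$ is odd. Then $B+\frac14$ has order $-2$, and its principal symbol is a fixed nonzero multiple of the second-order average~\cite{Gu78,Ur85,MR19}
$$\frac1{2\pi}\int_0^{2\pi}V^2dt-\frac1{2\pi}\iint_{0<s<t<2\pi}W(t)W(s)\sin(t-s)\,ds\,dt=\frac1{2\pi}\int_0^{2\pi}V^2dt+\sum_{n\ \mathrm{even}}\frac{|W_n|^2}{n^2-1}.$$
Here $W$ is the normal derivative of $V$ along the geodesic. It is $\pi$-periodic, with Fourier coefficients $W_n$.

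Suppose that this symbol is a constant $b$. Then $\operatorname{tr}e^{-tH}-\operatorname{tr}e^{t\Delta}=b\,t\log t+O(t)$. Heat expansions contain no logarithm, so $b=0$, and $V$ vanishes on every geodesic with $W_0=0$. Reversing the orientation changes the sign of $W_0$, so such a geodesic passes through every point. Thus $V=0$.

\subsection{Zelditch's invariant}

Now let $V=0$. Along a geodesic, let $K$ be the curvature and $K_\nu$ its normal derivative. Let $y_1,y_2$ be the Jacobi fields with initial data $(1,0)$ and $(0,1)$. Every nonzero Jacobi field is periodic and vanishes twice per period~\cite{Be78}. Moreover, $K_\nu$ is orthogonal to every product of three Jacobi fields~\cite[\S2]{Ze14}. Zelditch's formula~\cite{Ze96,Ze97}, in the form reproduced in~\cite{MR16}, states that the symbol of $B$ is $-q_0$, where
$$q_0=\frac1{8\pi}\int_0^{2\pi}K\,dt+\frac1{24\pi}\iint_{s<t}K_\nu(t)K_\nu(s)\big[y_1^3(t)y_2^3(s)-3(y_1^2y_2)(t)(y_1y_2^2)(s)\big]ds\,dt.$$
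By the orthogonality, the bracket may be replaced by $-\frac12\big(y_2(t)y_1(s)-y_1(t)y_2(s)\big)^3$.

Write $y_1+iy_2=\varrho^{-1}e^{i\theta}$ and use $\theta\in\IR/2\pi\mathbb Z$ as parameter. Then $dt=\varrho^{-2}d\theta$ and $K=\varrho^3(\varrho''+\varrho)$. The function $\kappa=\varrho^{-5}K_\nu$ has Fourier coefficients $\kappa_{\pm1}=\kappa_{\pm3}=0$. Since $\frac16\sin^3\theta$ is the Cauchy kernel of $(\partial^2+1)(\partial^2+9)$, we obtain
$$1-4q_0=\cE_1+\cE_2,\qquad\cE_1=1-\frac1{2\pi}\int_0^{2\pi}(\varrho^2-\varrho'^2)d\theta,\qquad\cE_2=\sum_{n\neq\pm1,\pm3}\frac{|\kappa_n|^2}{\varpi(n)},$$
where $\varpi(n)=(n^2-1)(n^2-9)$.

Assume that $q_0$ is constant and that $g$ is not round. The constant term of the heat trace is $\frac13$, as on the round sphere, and this forces $q_0=\frac14$. Thus
\begin{equation}\label{e:zero}
\cE_1+\cE_2=0\quad\text{on }G.
\end{equation}
We derive a contradiction by an index argument, in the spirit of the uniqueness theorems of Hopf and Alexandrov.

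Associate with a unit vector $v$ the direction of the Jacobi field vanishing at its base point. This identifies $S\IS^2\simeq\IR P^3$ with the bundle of oriented directions of $TG$. The antipodal map $\iota$ of this bundle moves $v$ to its first conjugate point. Let $\pi+c(v)$ be the first conjugate time, so that $c\circ\iota=-c$. On a fibre,
\begin{equation}\label{e:c}
c(\theta)=\int_\theta^{\theta+\pi}\varrho^{-2}-\frac12\int_0^{2\pi}\varrho^{-2}.
\end{equation}
The contact planes form a connection on this bundle. Let $\nabla c$ be the horizontal differential of $c$, which we view as a vector of $TG$ by means of a metric. We say that $z\in G$ is
\begin{itemize}
\item of \emph{type I} if $c$ has exactly two zeros on the fibre, both simple;
\item of \emph{type II} if $\nabla c$ has no zero on the fibre and has degree $-1$ there.
\end{itemize}
Both conditions are open.

\begin{lemm}\label{l:I}
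If $\cE_1\leq0$ and $K\not\equiv1$ on a geodesic, then it is of type I.
\end{lemm}

\begin{proof}
For any smooth $\varrho>0$, define $c$ by~\eqref{e:c} and set $\Pi(\varrho)=\int(\varrho^2-\varrho'^2)\int\varrho^{-2}$. Our geodesic has $\Pi\geq4\pi^2$.

Suppose that $c$ has a double zero at $\theta=0$, and scale $\varrho$ so that $\int\varrho^{-2}=2\pi$. The function $\varrho(\theta)\exp(i\int_0^\theta\varrho^{-2})$ then takes opposite values at the ends of $[0,\pi]$, and at the ends of $[\pi,2\pi]$. Wirtinger's inequality on these intervals gives $\Pi\leq4\pi^2$, a form of the planar Blaschke--Santal\'o inequality. Equality requires $\varrho''+\varrho=\varrho^{-3}$, that is, $K\equiv1$. So the zeros of $c$ on our geodesic are simple.

To count them, deform $\varrho$ into $\varrho_a=\varrho+a\cdot(\cos\theta,\sin\theta)$, with $a$ in the bounded convex set where $\varrho_a>0$. The first factor of $\Pi$ is unchanged and the second is strictly convex in $a$. Choose a ray from $0$ along which $\Pi$ increases, and whose exit point has a unique supporting line. No double zero appears along the ray, so the number of zeros is constant. At the exit point $\varrho_a$ has a single zero $\theta_*$, and near that point the mass of $\varrho_a^{-2}$ concentrates at $\theta_*$. The zeros of $c$ are then close to $\theta_*$ and $\theta_*+\pi$, where $c$ is strictly monotone. Hence there are two.
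\end{proof}

Set
$$w(\theta)=\int_\theta^{\theta+\pi}\kappa(\theta')\sin^3(\theta'-\theta)\,d\theta'=12\sum_{n\ \mathrm{even}}\frac{\kappa_n}{\varpi(n)}e^{in\theta}.$$
Let $y$ be a Jacobi field with consecutive zeros $0$ and $\tau$. The variation of the conjugate time in the direction of a Jacobi field $Y$ is $-\dot y(\tau)^{-2}\int_0^\tau K_\nu Yy^2dt$. Identify $Y=\varrho^{-1}\sin(\theta-\alpha)$ with $e^{i\alpha}$. The variation formula becomes
\begin{equation}\label{e:grad}
\nabla c(\theta)=-\varrho(\theta+\pi)^{-2}\big(w(\theta)+\tfrac i3w'(\theta)\big)e^{i\theta}.
\end{equation}

\begin{lemm}\label{l:II}
Let $\kappa\not\equiv0$ be smooth and real, with $\kappa_{\pm1}=\kappa_{\pm3}=0$ and $\cE_2\leq0$. Then $(w+\frac i3w')e^{i\theta}$ has no zero and has degree $-1$.
\end{lemm}

\begin{proof}
The only negative weights in $\cE_2$ come from $\varpi(\pm2)=-15$. Hence $w_2\neq0$ and
\begin{equation}\label{e:neg}
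\sum\nolimits'\varpi(n)|w_n|^2\leq30|w_2|^2,
\end{equation}
where $\sum'$ runs over the even $n\neq\pm2$. Over all even $n$, the series $\sum(n^2-1)^{-1}$ and $\sum(n^2-9)^{-1}$ telescope to zero. It follows that $\sum'1/\varpi=\frac2{15}$ and $\sum'n^2/\varpi=\frac8{15}$.

Suppose that $w$ has a double zero, say at $0$. Then $2\operatorname{Re}w_2=-\sum'\operatorname{Re}w_n$ and $4\operatorname{Im}w_2=-\sum'n\operatorname{Im}w_n$. The Cauchy--Schwarz inequality gives the reverse of~\eqref{e:neg}. Equality forces $w_n=(a+ibn)/\varpi(n)$ in $\sum'$. Smoothness gives $a=b=0$, and then $w_2=0$, a contradiction.

Multiplying the $w_n$, $n\neq\pm2$, by a factor in $[0,1]$ preserves~\eqref{e:neg}. We may therefore deform $w$ to its second harmonic without creating a double zero. For that harmonic the degree is $-2+1=-1$.
\end{proof}

\subsection{The index argument}

The geodesics on which $K\equiv1$ form an analytic subset of $G$. It is finite, since an arc of geodesics sweeps out an open set. By~\eqref{e:zero} and the two lemmas, every other geodesic is of type I or II.

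We remove the exceptional geodesics by a local modification. Near one of them, $z_0$, write $K-1=a(t)y^m+O(y^{m+1})$ in Fermi coordinates, with $a\not\equiv0$. On the nearby geodesic $y=\eps\sin(t-\beta)+O(\eps^2)$, one has $K-1=O(\eps^m)$. Hence $c$, its derivative along the fibre, $y_1-\cos t$ and $y_2-\sin t$ are all $O(\eps^m)$. Periodicity of the Jacobi fields gives $\int(K-1)(y_1\cos t+y_2\sin t)\,dt=0$, so $\cE_1=O(\eps^{2m})$. On the other hand,
$$\eps^{1-m}\kappa\longrightarrow m\,a(t)\sin^{m-1}(t-\beta)\not\equiv0,$$
uniformly in $\beta$. By~\eqref{e:zero}, this limit satisfies the hypotheses of Lemma~\ref{l:II}. Therefore $|\nabla c|\geq c_0\eps^{m-1}$, and a punctured neighbourhood of $z_0$ is of type II.

A bounded change of connection alters $\nabla c$ by $O(\eps^m)$. We may thus make the connection trivial near $z_0$, in a linear trivialization of $TG$ with fibre angle $\vartheta$, and keep type II on the punctured neighbourhood. Now add to $c$ a small multiple of $\chi(z)\cos\vartheta$. Here $\chi$ equals $1$ near $z_0$ and is supported where the connection is trivial. This preserves type II away from $z_0$, and makes $z_0$ of type I. We still have $c\circ\iota=-c$.

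Every point of $G$ is now of type I or II, so $\Sigma=\{c=0\}$ is a smooth closed surface. Choose a compact subsurface $D\subset G$ made of points of type I, whose interior contains all the points that are not of type II. The connection form restricts to a $1$-form on $\Sigma$. This form vanishes only where $\nabla c=0$, hence only over $D$.

Over $D$, the surface $\Sigma$ consists of two sections, distinguished by the sign of the derivative of $c$ along the fibre. On each section $v(z)$, the $1$-form is a nonvanishing multiple of $\nabla c$. Its total index is therefore the winding number of $\nabla c/v$ along $\partial D$, where $TG$ is viewed as a complex line bundle $L$. Over the complement of the interior of $D$, the map $v\mapsto v\otimes\nabla c(v)\in L^2$ has degree zero on each fibre. Averaging its argument gives a homotopy to a nonvanishing section $\zeta$ of $L^2$. The winding number is thus that of $\zeta/v^2$ along $\partial D$, which is the Euler number $4$ of $L^2$. By the Poincar\'e--Hopf theorem, $\chi(\Sigma)=8$.

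On the other hand, the components of $\Sigma$ that avoid the fibres over $D$ are tori. Let $\Sigma_0$ be a component that meets such a fibre. It separates $\IR P^3$, so it contains both zeros of $c$ on that fibre. Hence $\iota\Sigma_0=\Sigma_0$, and $\iota$ exchanges the two sides of $\Sigma_0$, because it changes the sign of $c$. No other component can then be $\iota$-invariant, so $\Sigma_0$ is unique and $\chi(\Sigma)\leq2$. This contradiction proves Proposition~\ref{p:nonconst}.\qed

\appendix
\section{Subanalytic families}\label{a:sub}

Globally subanalytic sets form an o-minimal structure; see~\cite{vdD98}. They are stable under first-order definitions, which include derivatives, and they admit definable choice. In a subanalytic family of subsets of $\IR$, the number of connected components is bounded. A subanalytic family of functions of one variable is piecewise analytic.

The preparation theorem~\cite{LR97} states that a real subanalytic family $f(q,s)$ is piecewise of the form $a(s)|q-q_0(s)|^\beta U(q,s)$. Here $\beta$ takes finitely many rational values, $C^{-1}\leq U\leq C$, and $q_0(s)$ lies outside the piece. In particular, $|f(q')|\leq C|f(q)|$ when $|q'-q|\leq d(q)/2$.

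To deduce~\eqref{e:tame}, refine the subdivision so that $f^{(n)}$ and $f^{(n+1)}$ have constant signs. On one side of $q$ one has $|f^{(n)}|\geq|f^{(n)}(q)|$. An $n$-th finite difference with step $d/2n$ on that side gives $|f^{(n)}(q)|\leq C|f(q)|d^{-n}$. Complex functions are treated through their real and imaginary parts.

\end{document}
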